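\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\f}{\mathfrak f}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[From unitary to orthogonal and symplectic universality]
{Unitary universality implies orthogonal and symplectic universality
for Laguerre-type and Hermite-type ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that whenever the Christoffel--Darboux kernel of a unitary ensemble
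has a scaling limit of infinite rank, the matrix kernels of the corresponding
orthogonal and symplectic ensembles converge in the same scaling. Their limits
are obtained from the unitary one by an explicit finite rank correction. The
potentials may be arbitrary polynomials of bounded degree or smooth varying
potentials, and nothing is assumed about the equilibrium measure. Besides the
Bessel, Airy and sine limits, the result covers the Painlev\'e limits at
critical points. For polynomial potentials we also obtain the optimal rates in
the bulk, $n^{-1}$ for $\beta=1$ and $n^{-1/2}$ for $\beta=4$.
\end{abstract}

\maketitle

\section{Introduction}

We study the invariant random matrix ensembles attached to a weight of
Laguerre type or of Hermite type,
\[
 w(x)=x^\alpha e^{-V(x)}\ \text{ on }J=(0,\infty),\ \alpha>0,
 \qquad\text{or}\qquad w(x)=e^{-V(x)}\ \text{ on }J=\R .
\]
Let $n$ be even and let $\Delta$ be the Vandermonde determinant. The orthogonal
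($\beta=1$) and unitary ($\beta=2$) ensembles have $n$ eigenvalues, with
densities proportional to $|\Delta|\prod\sqrt{w(\lambda_j)}$ and
$\Delta^2\prod w(\lambda_j)$. The symplectic ensemble ($\beta=4$) has $n/2$
eigenvalues, with density proportional to $\Delta^4\prod w(\lambda_j)$.

Let $p_j$ be the orthonormal polynomials for $w$, let $\phi_j=p_j\sqrt w$, and
let $K(x,y)$ be the kernel of the orthogonal projection onto
$H=\operatorname{span}(\phi_0,\dots,\phi_{n-1})$. Write $\varepsilon$ for the
operator with kernel $\frac12\sgn(x-y)$. With the $n\times n$ matrices
$M_1=(\langle\phi_j,\varepsilon\phi_k\rangle)$ and
$M_4=(\langle\phi_j,\phi_k'\rangle)$, put
\begin{gather*}
 S_1(x,y)=-\sum\phi_j(x)(M_1^{-1})_{jk}\,\varepsilon\phi_k(y),\qquad
 S_4(x,y)=\sum\phi_j'(x)(M_4^{-1})_{jk}\,\phi_k(y),\\
 D_\beta(x,y)=-\partial_yS_\beta(x,y),\qquad
 I_\beta(x,y)=\int_y^xS_\beta(t,y)\,dt .
\end{gather*}
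Both $D_\beta$ and $I_\beta$ are antisymmetric. The eigenvalue statistics are
determined by $K$ for $\beta=2$, and for $\beta=1,4$ by the matrix kernels
\cite{TW}
\begin{equation}\label{matrix}
 \begin{pmatrix}S_1(x,y)&D_1(x,y)\\ I_1(x,y)-\frac12\sgn(x-y)&S_1(y,x)\end{pmatrix},
 \qquad
 \frac12\begin{pmatrix}S_4(x,y)&D_4(x,y)\\ I_4(x,y)&S_4(y,x)\end{pmatrix}.
\end{equation}

Deift, Gioev, Kriecherbauer and Vanlessen \cite{DGKV} proved, for a fixed
polynomial $V$ on the half-line, that these kernels have universal limits at the
hard edge, at the soft edge and in the bulk. The Hermite case is due to Deift
and Gioev \cite{DG}. These proofs use Widom's formula \cite{W} for $S_\beta-K$,
and their central difficulty is to show that a matrix in that formula remains
invertible in the limit. Kriecherbauer and Shcherbina \cite{KS} and Shcherbina
\cite{Sh} controlled this matrix for analytic varying weights with a regular
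equilibrium measure. For the eigenvalue processes, universality is now known
for general $\beta$ in the bulk and at regular soft edges
\cite{BEY,BFG,KRV,BH}. Rider and Waters \cite{RW} proved it at the hard edge for
$\beta\ge1$ and polynomial potentials satisfying a convexity condition.

For $\beta=2$ there are many further limits. They arise at singular points of
the equilibrium measure and involve Painlev\'e transcendents
\cite{BI,CK1,CK2,CV}. In the physics literature, multicritical points for
$\beta=1$ were considered in \cite{BN}, and the idea of deducing the
$\beta=1,4$ limits from the unitary one appears, for the hard edge, in
\cite{SV}. We know of no published proof that the kernels \eqref{matrix}
converge at singular points. Here we show that every unitary limit of infinite
rank has an orthogonal and a symplectic counterpart, and we compute them.

Let $n$, $w$, a centre $x_0$ and a scale $h>0$ all depend on an index that tends
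to infinity and is suppressed. We assume one of the following.
\begin{itemize}
\item[(P)] $V$ is a polynomial of bounded degree and $\alpha\ge\alpha_0>0$.
The coefficients of $V$ (subject to integrability of $w$), $\alpha$, $x_0$ and
$h$ are otherwise arbitrary.
\item[(S)] $V=nU$ with $n\to\infty$, where the functions $U$ are bounded in
$C^\infty$ on compact subsets of $\overline J$ and $U(x)/\log|x|\to\infty$
uniformly as $|x|\to\infty$. The exponent $\alpha$ is fixed, $x_0$ is bounded,
and $n^{-C}\le h\le n^{-c}$ for some $c,C>0$.
\end{itemize}
For a kernel $F$ let $\widehat F(\xi,\eta)=hF(x_0+h\xi,x_0+h\eta)$. As in
\cite{DGKV}, the rescaled matrix kernels are those built from
$\widehat S_\beta$ by \eqref{matrix}.

\begin{theorem}[transfer]\label{T1}
Assume {\rm(P)} or {\rm(S)}. Suppose that $\widehat K\to K^\infty$ uniformly on
$J_0\times J_0$ for some open interval $J_0$, and that $K^\infty$ has infinite
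rank. Then $(J-x_0)/h$ converges to an interval $J^\infty$. For $\beta=1,4$, the
kernels $\widehat S_\beta$ converge with their first derivatives, locally
uniformly on $J^\infty\times J^\infty$. In particular the rescaled matrix
kernels converge. The interval $J^\infty$ and the limits $S_\beta^\infty$ depend
only on $K^\infty$.
\end{theorem}

To describe the limits, write $[u,v]=u_1v_2-u_2v_1$. We show in Proposition
\ref{P:lim} that the following holds after a translation and possibly a
reflection. Either $J^\infty=\R$, and we put $\sigma=1$, or
$J^\infty=(0,\infty)$, and we put $\sigma(x)=x$. Moreover
\begin{equation}\label{lax}
 K^\infty(x,y)=\frac{[\Psi(x),\Psi(y)]}{x-y},\qquad \Psi'=A\Psi,
\end{equation}
where $\Psi=(\psi_1,\psi_2)^t$ is real and $\sigma A$ is a traceless matrix
polynomial. On the half-line, the residue $A_0$ of $A$ at $0$ has eigenvalues
$\pm\alpha/2$ with $\alpha>0$. There is $k\in\{\frac12,1,\frac32,\dots\}$ with
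$K^\infty(x,x)\asymp x^{k-1}$ as $x\to+\infty$. In the sectors
\[
 \Sigma_j=\{z\in\C_+:\ j\pi/k<\arg z<(j+1)\pi/k\}
\]
with $j$ odd, $\Psi$ decays exponentially. A second solution
$X=(\chi_1,\chi_2)^t$ decays exponentially in those with $j$ even, and satisfies
$\Im X=\pi\Psi$ on $J^\infty$.

Let $\g$ be the space of functions $e=\ba\Psi/\sigma$, where $\ba$ is a row
vector of real polynomials. For such $e$ put $e^\sharp=\ba X/\sigma$. We use two
further spaces.
\begin{itemize}
\item $\g_\beta$ is the finite-dimensional space of $e\in\g$ that are
$O(x^{k/2-1})$ as $x\to+\infty$ and, on the half-line, satisfy the edge
condition
\begin{equation}\label{edge}
 \ba(0)A_0=-\tfrac\alpha2\,\ba(0)\quad(\beta=1),\qquad
 \ba(0)A_0=\tfrac\alpha2\,\ba(0)\quad(\beta=4).
\end{equation}
\item $\f_4$ consists of the real primitives of elements of $\g$ that tend to
zero along rays in the odd sectors and, on the half-line, vanish at $0$.
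$\f_1$ consists of the functions $\pi^{-1}\Im F$ on $J^\infty$, where
$F'=e^\sharp$ for some $e\in\g$, $F$ tends to zero along rays in the even
sectors and, on the half-line, $z^{\alpha/2}F(z)$ is real for $z<0$.
\end{itemize}

\begin{theorem}[the limit kernels]\label{T2}
Let $\beta\in\{1,4\}$ and let $e_1,\dots,e_r$ be a basis of $\g_\beta$. There are
unique $f_1,\dots,f_r\in\f_\beta$ such that
\begin{equation}\label{sym}
 \sum_{j=1}^r\big(e_j(x)f_j'(y)+f_j'(x)e_j(y)\big)
 =-(\partial_x+\partial_y)K^\infty(x,y).
\end{equation}
The limit in Theorem \ref{T1} is
$S_\beta^\infty(x,y)=K^\infty(x,y)+\sum_{j}e_j(x)f_j(y)$.
\end{theorem}

Equation \eqref{sym} fixes the $f_j'$ up to an antisymmetric $r\times r$ matrix,
and the requirement $f_j\in\f_\beta$ is a finite linear system for that matrix.
For the sine kernel $r=0$. For the Airy and Bessel kernels $r=1$, and one obtains
the limits of \cite{DGKV}. For instance, at a hard edge
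$e_1=x^{-1/2}J_{\alpha\pm1}(\sqrt x)$, with $+$ for $\beta=1$ and $-$ for
$\beta=4$. These limits therefore hold for varying weights wherever the unitary
ones do, however many cuts or singular points there are.

\begin{corollary}\label{C1}
In Theorem \ref{T1}, the rescaled correlation functions for $\beta=1,4$ and the
gap probabilities of compact intervals in $J^\infty$ converge. If $J^\infty$ is a
half-line, so does the distribution function of the rescaled smallest
eigenvalue. The limits depend only on $K^\infty$.
\end{corollary}

The next result concerns critical points. At a quadratic zero of the
equilibrium density, the unitary double scaling limit \cite{BI,CK1} is
\eqref{lax} with
\begin{equation}\label{PII}
 A(x)=\begin{pmatrix}4xq&4x^2+s+2q^2+2q'\\-4x^2-s-2q^2+2q'&-4xq\end{pmatrix}.
\end{equation}
Here $q=q(s)$ is the Hastings--McLeod solution of Painlev\'e II, $\psi_1$ is
even, $\psi_2$ is odd, and
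$\psi_1-i\psi_2=\pi^{-1/2}e^{i(4x^3/3+sx)}+O(1/x)$ on $\R$.

\begin{corollary}[critical points]\label{C2}
The orthogonal and symplectic matrix kernels have universal limits in the double
scaling regimes where a soft edge meets the hard edge \cite{CK2} (with
$\alpha>0$), where the density vanishes to order $5/2$ at an edge \cite{CV}, and
where it vanishes quadratically in the interior \cite{CK1}. In the last case
\begin{multline*}
 S_\beta^\infty(x,y)=K^\infty(x,y)
 -\psi_1(x)\int_{\infty_\beta}^y\big(4t\psi_1+(2q+\kappa_\beta)\psi_2\big)dt\\
 -\psi_2(x)\int_{\infty_\beta}^y\big(4t\psi_2+(2q-\kappa_\beta)\psi_1\big)dt,
\end{multline*}
where $\infty_1=+\infty$, $\infty_4=i\infty$, and
\[
 \kappa_\beta=2q+4\,\frac{\int_{\Gamma_\beta}t\psi_2(t)\,dt}
 {\int_{\Gamma_\beta}\psi_1(t)\,dt},\qquad \Gamma_1=\R,\quad\Gamma_4=i\R .
\]
The denominators do not vanish for any real $s$.
\end{corollary}

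The estimate behind Theorem \ref{T1} also determines the rate in the bulk.

\begin{theorem}[bulk]\label{T3}
Let $\alpha$ be fixed and $V=nU_n$, where the polynomials $U_n$ converge to a
polynomial of the same degree, with equilibrium density $\omega$. Let $x_0$ range
over a compact subset of $\{x\in J:\omega(x)>0\}$ and take $h=1/K(x_0,x_0)$. With
$K^\infty=\frac{\sin\pi(\xi-\eta)}{\pi(\xi-\eta)}$, we have locally uniformly
\[
 \widehat S_1-K^\infty=O(n^{-1}),\qquad \widehat S_4-K^\infty=O(n^{-1/2}),\qquad
 \partial_\eta(\widehat S_\beta-K^\infty)=O(n^{-1}).
\]
\end{theorem}

After a dilation this includes the weights of \cite{DGKV}, where the error for
$S_1$ is $O(n^{-1/2})$. The three orders are attained already for linear $V$.
There $S_\beta-K$ is a product of two functions whose asymptotics are given in
\cite[\S\S4--5]{DGKV}; see also \cite{FFG}. In that example the $(2,1)$ entry for
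$\beta=4$, an integral of $\widehat S_4$, also has an error of exact order
$n^{-1/2}$. The $O(n^{-1})$ stated for this entry in
\cite[Theorem 1.6, arXiv version]{DGKV} should thus read $O(n^{-1/2})$.

\begin{remark}
Theorem \ref{T1} fails for limits of finite rank. Take $n=2$,
$V=N(x^2-1)^2+cx$, $x_0=1$, $h=N^{-1/2}$ and $N\to\infty$. Then $K^\infty$ does
not depend on $c$, but the single symplectic eigenvalue lies near $1$ with
limiting probability $1/(1+e^{2c})$.

It also fails for unrestricted weights. Multiply $e^{-nx^2}$, outside
$[-\delta,\delta]$, by a function made of very thin, closely spaced spikes with
local mean $1$. This changes $K$ on $[-\delta,\delta]^2$ as little as we please,
but it confines the orthogonal ensemble to $[-\delta,\delta]$. Some subinterval
of length $1/n$ then holds at least $1/(3\delta)$ eigenvalues on average. For
small $\delta$ this contradicts the conclusion.

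We keep the restrictions of \cite{DGKV} to even $n$ and $\alpha>0$, and we claim
no rate in Theorem \ref{T1}.
\end{remark}

We never estimate the determinant of Widom's matrix. Section \ref{S2} recalls the
form of his correction and proves positivity properties that hold for every
weight. In Section \ref{S3} these give sharp bounds on the correction wherever
the $\phi_j$ oscillate rapidly. Section \ref{S4} shows that every limit of
infinite rank has such a region at infinity, and proves a uniqueness lemma by a
maximum principle. The main results follow in Section \ref{S5}.

\section{Widom's formula and positivity}\label{S2}

We drop the index $\beta$ and put
\[
 T=S-K,\qquad \Omega=(\partial_x+\partial_y)K .
\]
The definitions give, for $f\in H$,
\begin{equation}\label{repr}
 \int S_1(x,t)f(t)\,dt=f(x),\qquad \int f(t)S_4(t,y)\,dt=f(y).
\end{equation}
The antisymmetry of $D$ reads
\begin{equation}\label{anti}
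 \partial_yT(x,y)+\partial_xT(y,x)=-\Omega(x,y).
\end{equation}

\subsection{The form of the correction}
In this subsection $V$ is a polynomial and $n>\deg V+2$. Let
$\Psi=\sqrt b\,(\phi_n,\phi_{n-1})^t$ with $b=\int x\phi_n\phi_{n-1}$. Then
\eqref{lax} holds for $K$. By the ladder relations \cite{CI}, with $v=-\log w$,
\begin{equation}\label{ladder}
 A=\begin{pmatrix}-\frac12v'-a_{12}&a_{11}\\-a_{22}&\frac12v'+a_{12}\end{pmatrix},
 \qquad a_{ij}(x)=\int\frac{v'(x)-v'(t)}{x-t}\,\psi_i\psi_j(t)\,dt .
\end{equation}
For $z\in\C_+$ define
\[
 g^*(z)=w(z)^{-1/2}\int\frac{g(t)\sqrt{w(t)}}{t-z}\,dt,\qquad X=\Psi^*,
\]
so that $\Im g^*=\pi g$ on $J$. If $g$ is orthogonal to $t^j\sqrt w$ for all
$j<l$, then
\begin{equation}\label{star}
 (pg)^*=p\,g^*\quad(\deg p\le l),\qquad
 (\sigma g')^*=\sigma\,(g^*)'\quad(\deg V\le l).
\end{equation}
Indeed, in each case the difference (after an integration by parts in the
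second) is an integral of $g\sqrt w$ against a divided difference of $p$ or of
$\sigma w'/2w$. It follows that $X'=AX$ and $[\Psi,X]=-1$, and that
$(c\cdot\Psi)(c\cdot X)$ is a Herglotz function for every real vector $c$.

We define $\g$ and $e^\sharp$ as in the Introduction, and call $\ba$ the
\emph{coefficient} of $e$. The properties just listed are preserved when $\Psi$
and $X$ are multiplied by a matrix in $SL_2(\R)$ (a \emph{change of gauge}), and
under affine changes of variable.

The following is Widom's theorem \cite{W} without the values of the
coefficients.

\begin{lemma}\label{L:W}
We have $T(\cdot,y)\in\g$ and $\partial_yT\in\g\otimes\g$, with coefficients of
degree at most $\deg V$. The function $T(\cdot,y)$ satisfies \eqref{edge}. For
$\beta=1$, let $T^*(x,z)=(T(x,\cdot))^*(z)$. Then
$\partial_zT^*(x,\cdot)=(\partial_yT(x,\cdot))^\sharp$.
\end{lemma}

\begin{proof}
Since $A$ is traceless,
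\begin{equation}\label{Om}
 \Omega(x,y)=\Big[\frac{A(x)-A(y)}{x-y}\Psi(x),\Psi(y)\Big]\in\g\otimes\g .
\end{equation}
Put $Z(x,y)=\int\Omega(x,t)S(y,t)\,dt$. Apply $(Kf)'=Kf'+\Omega f$ to
$f=I_4(\cdot,y)$ and to $f=S_1(x,\cdot)$. With \eqref{repr} and \eqref{anti} this
gives
\begin{equation}\label{Wid}
\begin{aligned}
 \beta=4:&\quad T(x,y)=\int\Omega(x,t)I(t,y)\,dt,\qquad\partial_yT=-Z,\\
 \beta=1:&\quad \partial_yT(x,y)=-Z(y,x)=(Z-\Omega)(x,y),\qquad
 T(x,\cdot)=\varepsilon\,\partial_yT(x,\cdot).
\end{aligned}
\end{equation}
Hence $T(\cdot,y)\in\g$. For $\bb=\ba/\sigma$ we have
\begin{equation}\label{Kg}
 K(\bb\Psi)(y)=\bb_2(y)\psi_2(y)-\Big[\Psi(y),\int\Psi(t)\,
 \frac{\bb(y)-\bb(t)}{y-t}\Psi(t)\,dt\Big],
\end{equation}
so $K$ preserves $\g$. Inserting $S=K+T$ in $Z$ shows that $Z\in\g\otimes\g$.

The vectors $\Psi_0=\lim_{x\to0}\Psi/\sqrt w$ and $X_0=\lim_{z\to0}\sqrt wX$ are
eigenvectors of $A_0$ for $\alpha/2$ and $-\alpha/2$. Let $\ba$ be the
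coefficient of $e=T(\cdot,y)$. For $\beta=1$ we have $e\in H$, so
$\ba(0)\Psi_0=0$. For $\beta=4$ we have $e\perp H$, so
$\ba(0)X_0=\int e\sqrt w=0$. This is \eqref{edge}. The last claim follows from
\eqref{star}, because $T(x,\cdot)\perp H$ for $\beta=1$.
\end{proof}

\subsection{Positivity}
The next two lemmas do not use the form of $V$.

\begin{lemma}\label{L:4}
Let $\beta=4$. Then $I(x,y)>0$ for $x>y$, and
\begin{equation}\label{E1}
 \int\frac{I(x,y)^2}{(x-y)^2}\,dx=2S(y,y).
\end{equation}
For $x_1\neq y$ and
$g=I(x_1,y)\,\partial_yI(\cdot,y)-\partial_yI(x_1,y)\,I(\cdot,y)$,
\begin{equation}\label{E2}
 \int\frac{g(x)^2}{(x-x_1)^2}\,dx=\frac{2S(y,y)I(x_1,y)^2}{(x_1-y)^2}.
\end{equation}
\end{lemma}

\begin{proof}
If $g\in H$ vanishes at $x_1$, then $f=g/(x-x_1)\in H$, and integration by parts
gives $\int fg'=\frac12\int f^2$.

For $g=I(\cdot,y)$, \eqref{repr} says that $\int fg'=f(y)$. With $x_1=y$ this is
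\eqref{E1}, and $S(y,y)>0$ because $g\not\equiv0$. A zero $x_1\ne y$ would give
$\int f^2=0$, so there is none.

For the second choice of $g$, \eqref{repr} gives
$\int fg'=I(x_1,y)f'(y)-\partial_yI(x_1,y)f(y)$. By antisymmetry,
$g(y)=-I(x_1,y)S(y,y)$ and $g'(y)=-\partial_yI(x_1,y)S(y,y)$. This yields
\eqref{E2}.
\end{proof}

Since $I(\cdot,y)/(\cdot-y)\in H$, \eqref{E1} implies
\begin{equation}\label{I4}
 |I_4(z,y)|^2\le2|z-y|^2S_4(y,y)K(z,\bar z).
\end{equation}

\begin{lemma}\label{L:1}
Let $\beta=1$. Then $|S(x,y)|\le S(x,x)$. For $x,y\in J$ and $z\in\C_+$,
\begin{equation}\label{T*}
 |K(z,y)\,T^*(x,z)|\le\sqrt{K(y,y)}
 \Big(S(x,x)\sqrt{\frac{\pi}{\Im z}}+\frac{\sqrt{K(x,x)}}{\Im z}\Big).
\end{equation}
The function $S^*(x,z)=[\Psi(x),X(z)]/(x-z)+T^*(x,z)$, continued analytically in
$x$, satisfies
\begin{equation}\label{ratio}
 |S^*(\bar z,z)|\le\frac1{2\Im z}.
\end{equation}
\end{lemma}

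\begin{proof}
The operator $S$ is the projection onto $H$ along $(\varepsilon H)^\perp$. By de
Bruijn's formula \cite{dB}, the integral of $\det f_j(\lambda_l)$ over
$\lambda_1<\dots<\lambda_n$ is a constant times
$\operatorname{Pf}\langle f_j,\varepsilon f_l\rangle$. Start from $f_j=\phi_j$ and
replace one of these functions by $f$. The Pfaffian is multiplied by a coordinate
of $Sf$. By Cramer's rule, the determinant is multiplied by the same coordinate
of the element of $H$ that interpolates $f$ at $\lambda_1,\dots,\lambda_n$. So
$Sf$ is the expectation of this interpolant.

Lagrange's formula now gives
\[
 S(x,y)=c\sqrt{w(x)}\int_{J^{n-1}}|\Delta(\lambda)|\prod_j(x-\lambda_j)
 \sgn(y-\lambda_j)\sqrt{w(\lambda_j)}\,d\lambda,\qquad c>0,
\]
whence $|S(x,y)|\le S(x,x)$. By \eqref{star},
$K(z,y)T^*(x,z)=\int K(t,y)T(x,t)(t-z)^{-1}dt$, and Cauchy--Schwarz gives
\eqref{T*}. Finally, interpolating $\sqrt{w(t)}/(t-z)$ gives
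\[
 S^*(x,z)=(S(x,\cdot))^*(z)-\frac{\sqrt{w(x)/w(z)}}{x-z}
 =-\frac{\sqrt{w(x)/w(z)}}{x-z}\,
 \mathbb E\prod_j\frac{x-\lambda_j}{z-\lambda_j},
\]
a formula of the type found in \cite{BS}. At $x=\bar z$, both the quotient of
weights and the product have modulus one.
\end{proof}

\section{Bounds on the correction in an oscillatory region}\label{S3}

\begin{proposition}\label{P:osc}
Consider a sequence of weights as in Lemma \ref{L:W}, in affine coordinates in
which $(-\delta,\delta)\subset J$ and $\sigma(0)=1$. Suppose that, in some gauge,
\begin{equation}\label{WKB}
 X(z)=p(z)e^{iL\varphi(z)}\quad(|z|<\delta),\qquad L\to\infty,
\end{equation}
where $p$ and $\varphi$ are analytic and uniformly bounded, $\varphi$ is real on
$\R$, $\varphi(0)=0$ and $\varphi'(0)\ge c>0$. Suppose also that the coefficients
of $T(\cdot,y)$, $\partial_yT$ and, for $\beta=1$, $T^*(\cdot,z)$ have bounded
degree. Then on a real neighbourhood of $(0,0)$, which depends only on $\delta$,
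$c$ and the bounds,
\[
 T=O(1)\quad(\beta=1),\qquad T=O(\sqrt L)\quad(\beta=4),\qquad\partial_yT=O(L).
\]
\end{proposition}

\subsection{Amplitudes}
We shrink the disc as needed. A \emph{wave} is a function
$2\Re(a(t)e^{iLt})$ whose \emph{amplitude} $a$ is analytic on a fixed disc.
Derivatives of amplitudes are estimated by Cauchy's inequality. If $a=O(M)$, then
the primitive of $ae^{iLt}$ that vanishes at a fixed point $i\tau$, $\tau>0$, is
$(a/(iL)+O(M/L^2))e^{iLt}$ for $|t|<\tau/2$. To see this, integrate by parts
along the segment from $i\tau$ to $t$.

Write $\partial_yT=\sum e_j(x)g_j(y)$, with $e_j$ running through the functions
$x^i\psi_l/\sigma$. Let $G_j$ be the primitive of $g_j^\sharp$ that vanishes at
$z_0=\varphi^{-1}(i\tau)$. Then
\begin{equation}\label{dec}
 T(x,y)=\frac1\pi\sum e_j(x)\Im G_j(y)+u(x),\qquad u\in\g .
\end{equation}
Let $\|\cdot\|$ denote a fixed norm of the coefficients, and put
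\[
 M=1+\|\partial_yT\|/L,\qquad N=\|u\| .
\]
It suffices to show that $M=O(1)$, and that $N=O(1)$ for $\beta=1$ and
$N=O(\sqrt L)$ for $\beta=4$.

We pass to the variables $t=\varphi(x)$, $s=\varphi(y)$ and put
$\widetilde S(t,s)=S(x,y)/\varphi'(x)$, $\widetilde I(t,s)=I(x,y)$ and
$\widetilde D=-\partial_s\widetilde S$. On the real axis
$\Psi=(X-\bar X)/2\pi i$, so $[p,\bar p]=-2\pi i$. Inserting \eqref{WKB} into
\eqref{lax} and \eqref{dec} gives
\begin{equation}\label{St}
 \widetilde S(t,s)=S_0(t-s)+2\Re\Big[\big(a_-(t,s)e^{-iLs}+a_+(t,s)e^{iLs}
 +a_0(t)\big)e^{iLt}\Big],
\end{equation}
where $S_0(r)=\sin(Lr)/\pi r$. The kernel $K$ contributes $S_0$ and amplitudes
that are $O(1)$. Thus $a_\pm=O(M)$ and $a_0=O(N)$.

Conversely, $[p,\bar p]=-2\pi i$ implies $|\ba|\lesssim|\ba p|$ for real vectors
$\ba$. As the degrees are bounded, on any fixed real rectangle
\begin{equation}\label{equiv}
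 M\lesssim1+\sup(|a_-|+|a_+|),\qquad N\lesssim\sup|a_0| .
\end{equation}
With $I_0(r)=\int_0^rS_0$, integration of \eqref{St} gives
\begin{equation}\label{It}
 \widetilde I(t,s)=I_0(t-s)+E(t,s)-E(s,s),\qquad
 E(t,s)=2\Re\big(\mu(t,s)e^{iLt}\big).
\end{equation}
Here $\mu=\mu_-e^{-iLs}+\mu_+e^{iLs}+\mu_0(t)$, with
$\mu_\pm=a_\pm/(iL)+O(M/L^2)$ and $\mu_0=a_0/(iL)+O(N/L^2)$.

\subsection{The case $\beta=4$}
Let $B=1+(M+N)/L$, so that $\widetilde I$, $\mu_\pm$ and $\mu_0$ are $O(B)$.

\emph{Step 1: the diagonal.}
Since $x'(t)x'(s)/(x(t)-x(s))^2=(t-s)^{-2}+O(1)$, \eqref{E1} gives, for a fixed
small $\delta_1$,
\begin{equation}\label{loc}
 \int_{|r|<\delta_1}\frac{\widetilde I(s+r,s)^2}{r^2}\,dr
 \le2\widetilde S(s,s)+O(B^2).
\end{equation}
Freeze the amplitude at $t=s$. Then $\widetilde I(s+r,s)=G(r)+rW(r)$, where $W$
is a wave with amplitude $O(B)$ and
\[
 G(r)=I_0(r)+\gamma_1\sin Lr+\gamma_2(\cos Lr-1),\qquad
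 \gamma_1^2+\gamma_2^2=4|\mu(s,s)|^2 .
\]
Thus $\widetilde S(s,s)=L/\pi+\gamma_1L+O(B)$, while Plancherel's theorem gives
\[
 \int_\R\frac{G(r)^2}{r^2}\,dr=2\Big(\frac L\pi+\gamma_1L\Big)
 +\pi L(\gamma_1^2+\gamma_2^2).
\]
The range $|r|>\delta_1$ contributes $O(B^2)$. So do the terms of \eqref{loc} that
contain $W$, because $\int_{-\delta_1}^{\delta_1}G(r)e^{iLr}r^{-1}dr=O(B)$; the
non-oscillating parts of this integrand are odd and cancel. The terms linear in
$L$ and $\gamma_1$ on the two sides of \eqref{loc} agree, and we are left with
$\mu(s,s)=O(B/\sqrt L)$.

Letting $s$ vary over a period $2\pi/L$ separates the three frequencies. So
$\mu_\pm(s,s)$ and $\mu_0$ are each $O(B/\sqrt L)$. With
$\ell(s)=\frac12-E(s,s)$ we conclude that
\begin{equation}\label{diag}
 N\lesssim B\sqrt L,\qquad \ell=\tfrac12+O(B/\sqrt L),\qquad\ell'=O(B\sqrt L).
\end{equation}

\emph{Step 2: a rough bound.}
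Let $s<t$ range over two fixed intervals at positive distance. There
$I_0(t-s)-\frac12$ is a wave in $t-s$ with amplitude $O(1/L)$, which we absorb in
$\mu_-$. So $\widetilde I=\ell(s)+2\Re(\mu e^{iLt})$. This is positive by Lemma
\ref{L:4}, hence $2|\mu|\le\ell+O(B/L)$. Separating frequencies and using
\eqref{equiv} gives $M/L\lesssim1+B/\sqrt L$. With \eqref{diag} this yields
$B=O(1)$ and $N=O(\sqrt L)$.

\emph{Step 3: the sharp bound.}
Apply \eqref{E2} at a point $(t_1,s)$ of the same rectangle. Near $t_1$, the
function $g$ is a constant plus a wave with amplitude
\[
 \nu(t)=\widetilde I(t_1,s)\,\partial_s\mu(t,s)
 -\partial_s\widetilde I(t_1,s)\,\mu(t,s)=O(L).
\]
Hence $g=2\Re\big(\nu(t_1)(e^{iLt}-e^{iLt_1})\big)+O(L|t-t_1|)$. The right side of
\eqref{E2} is $O(L)$. Integrating only over $|t-t_1|<1/L$ gives
$L|\nu(t_1)|^2\lesssim L$.

Add the relations $\nu(t_1)=O(1)$ for the two points $t_1$ and $t_1+\pi/L$. The
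waves in $\widetilde I$ and $\partial_s\widetilde I$ cancel, and we obtain
$\ell\,\partial_s\mu-\ell'\mu=O(1)$. Since $\mu=O(M/L+L^{-1/2})$, \eqref{diag}
gives $\partial_s\mu=O(1+M/\sqrt L)$. But
$\partial_s\mu=a_+e^{iLs}-a_-e^{-iLs}+O(1)$. By \eqref{equiv},
$M\lesssim1+M/\sqrt L$, so $M=O(1)$.

\subsection{The case $\beta=1$}
By Lemma \ref{L:W},
\[
 T^*(x,z)=\sum e_j(x)G_j(z)+T^*(x,z_0),\qquad \pi u=\Im T^*(\cdot,z_0).
\]
By \eqref{WKB} there is a real $y$ with $|K(z_0,y)|\ge e^{cL}$. Also
$S(x,x)\lesssim L+M+N$. Therefore \eqref{T*} gives, with a smaller $c>0$,
\begin{equation}\label{small}
 N\lesssim\|T^*(\cdot,z_0)\|\lesssim e^{-cL}M .
\end{equation}
Suppose that $M\to\infty$ along a subsequence. We may assume that $a_\pm/M$
converge to analytic functions $\hat a_\pm$. By \eqref{equiv} they are not both
zero.

The function $S^*(x,y)-T^*(x,z_0)$ is $2\pi i\varphi'(x)$ times the part of
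\eqref{St} that carries the factor $e^{iLs}$. Take $t=\bar s$ with
$\eta=\Im s>0$ fixed and smaller than $c$. The term containing $a_+$ has modulus
$|a_+(\bar s,s)|$, and the other one is $O(Me^{-2L\eta})$. By \eqref{small},
$T^*(x,z_0)=o(M)$. So \eqref{ratio} gives $\hat a_+(\bar s,s)=0$ for an open set
of $s$, and therefore $\hat a_+\equiv0$.

Now let $\theta\ge0$ be a smooth bump function. The variance of
$\sum_j\theta(\varphi(\lambda_j))$ is \cite{TW}
\begin{multline}\label{var}
 \int\theta(t)^2\widetilde S(t,t)\,dt-\iint\theta(t)\theta(s)
 \Big(\widetilde S(t,s)\widetilde S(s,t)\\
 -\widetilde D(t,s)\big(\widetilde I(t,s)-\tfrac12\sgn(t-s)\big)\Big)dt\,ds .
\end{multline}
Insert \eqref{St} and \eqref{It}, and sort the terms by their degree in the
amplitudes.

The terms of degree zero give the variance for the $\beta=1$ sine process of
density $L/\pi$. It is $O(1)$, since the structure factor of that process is
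$O(|\xi|)$ uniformly in $L$.

The corrections to $S_0$, $S_0'$ and $I_0$, multiplied by $\theta(t)\theta(s)$,
have trace norms $O(M)$, $O(ML)$ and $O(M/L)$. Convolution with $S_0$,
$I_0-\frac12\sgn$ and $S_0'$ has operator norm $1$, $1/L$ and $L$. So the terms
of degree one are $O(M)$.

Antisymmetry of $\widetilde D$ gives $\hat a_-(s,t)=\overline{\hat a_-(t,s)}$.
With $\zeta=\hat a_-e^{iL(t-s)}$, the integrand of degree two is therefore
$M^2\big((2\Re\zeta)^2+(2\Im\zeta)^2+o(1)\big)$. The one remaining term contains
$E(s,s)$; it oscillates in $t$ and integrates to $o(M^2)$.

Hence \eqref{var} equals $-4M^2\iint\theta(t)\theta(s)|\hat a_-|^2+o(M^2)$. A
variance is nonnegative, so $\hat a_-\equiv0$. This contradiction proves
Proposition \ref{P:osc}. \qed

\section{Asymptotics of $\Psi$ and $X$ in the scaling limit}\label{S4}

In this section and in \S\ref{S5.1} we assume (P) and the hypothesis of Theorem
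\ref{T1}; infinite rank forces $n\to\infty$. We work in the rescaled variable.
Objects before the limit carry the subscript $n$, and we write $K$, $J$ for
$K^\infty$, $J^\infty$.

We use the following classical facts \cite[Ch.~IV--V]{Wa}. For a traceless
$2\times2$ system with rational coefficients, either all solutions grow at most
polynomially at infinity, or there are two formal solutions
$z^{\mu_\pm}(p_0^\pm+p_1^\pm z^{-1/2}+\cdots)e^{\pm i\Theta(z)}$, where
$p_0^\pm\ne0$ and $\Theta\ne0$ is a polynomial in $z^{1/2}$ without constant
term. In a sector about any given direction these are the asymptotic expansions
of true solutions. A solution that decays exponentially in a maximal sector keeps
its expansion in the two adjacent sectors.

\begin{proposition}\label{P:lim}
In a suitable gauge, $A_n$, $\Psi_n$ and $X_n$ converge, and the limits have the
properties listed before Theorem \ref{T2}. They are determined by $K$ up to a
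change of gauge. In a sector about the positive axis,
\begin{equation}\label{Xinf}
 X(z)=p(z)e^{i\Theta(z)},\qquad p_1=O(|z|^{\rho}),\quad p_2=O(|z|^{-\rho}),
\end{equation}
where $\rho\in\{0,\frac14\}$, $\Theta$ is real on that axis, and
$\Theta(z)\sim cz^k$ with $c>0$.
\end{proposition}

\begin{proof}
\emph{Convergence of $\Psi_n$ and $A_n$.}
Choose $y_1\ne y_2$ in $J_0$ with $K(y_1,y_2)\ne0$. The functions
$(x-y_i)K_n(x,y_i)$ are combinations of the components of $\Psi_n$, with
determinant $(y_1-y_2)K_n(y_1,y_2)$. So in some gauge $\Psi_n\to\Psi$ on $J_0$.
There is no relation $\ba\Psi=0$ with a nonzero polynomial $\ba$. Otherwise
$K(x,y)$ would be $f(x)f(y)$ times a polynomial, and so of finite rank.

Normalize the linear function $\sigma_n$ to have coefficient norm one, and let
$P_n=\sigma_nA_n$. If $\|P_n\|$ were unbounded, dividing
$\sigma_n\Psi_n'=P_n\Psi_n$ by it would give such a relation. So $A_n$ has limit
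points. Each satisfies $\Psi'=A\Psi$, which determines $A$.

If the endpoint of $J_n$ has a finite limit point, then $A$ has a pole there with
residue eigenvalues $\pm\lim\alpha_n/2\neq0$. If it tends to infinity, $A$ is a
polynomial. Hence $J_n$ converges. In the first case we translate so that all
endpoints are $0$. The differential equation and the maximum principle show that
the entire functions $z^{-\alpha_n/2}\Psi_n$ converge locally uniformly (omit the
power if $J=\R$). Since $\int K_n(x,y)^2dx=K_n(y,y)$, Fatou's lemma gives
\begin{equation}\label{L2}
 \int_J\frac{|\Psi(x)|^2}{1+x^2}\,dx<\infty .
\end{equation}

The quotient $\psi_1/\psi_2$ is a meromorphic Herglotz function that is not
rational, so it has infinitely many real zeros. At most one lies outside
$\overline J$, because $\phi_n/\phi_{n-1}$ is injective on $\R\setminus J_n$.
After a reflection if necessary, the zeros accumulate at $+\infty$.

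\emph{Limit points of $X_n$.}
The conditions $[\Psi_n,X_n]=-1$ and $\Im X_n=\pi\Psi_n$ fix $X_n$ up to a real
multiple $c_n\Psi_n$. If $c_n$ were unbounded, one of $\pm\psi_1^2$ would be a
Herglotz function, hence monotone on $J$, which is impossible. Let $X$ be a limit
point. Then $\psi_j\chi_j$ is a Herglotz function, so it is $O(|z|)$ on rays in
$\C_+$. On the half-line, $z^{\alpha/2}X$ is real for $z<0$.

\emph{Behaviour at infinity.}
Polynomial growth would make $z^{-\alpha/2}\psi_1$ a polynomial, so we are in the
second case of the dichotomy. No component of a formal solution vanishes, for
otherwise $A$ would be triangular and $\psi_1$ or $\psi_2$ would have no zeros in
$J$. As $A$ is real, $\Theta$ is real or purely imaginary on each real half-axis.
The zeros of $\psi_1$ force it to be real on the positive one. We choose its sign
so that $\Theta\sim cz^k$ with $c>0$. The two formal solutions are then conjugate,
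and the real solution $\Psi$ grows exponentially in $\Sigma_0$.

In each $\Sigma_j$ exactly one of $\Psi$, $X$ decays. They cannot both decay
because they are independent, and they cannot both grow because
$\psi_1\chi_1=O(|z|)$. So $X$ decays in $\Sigma_0$, and decay alternates between
$X$ and $\Psi$. This determines $X$. On all rays inside the sectors, $X$ is
asymptotic to a multiple of the formal solution with $e^{i\Theta}$, and $\Psi$ to
a multiple of the conjugate one.

Finally let $\rho=\Re\mu_+$. From $[p,\bar p]=-2\pi i$ we get
$\rho\in\{0,\frac14,\frac12,\dots\}$ and $K(x,x)\sim\Theta'(x)/\pi$. From
\eqref{L2} we get $\rho<\frac12$. If $\rho=\frac14$, the leading vector of $p$ is
a multiple of a real vector, and a change of gauge gives \eqref{Xinf}.
\end{proof}

Every nonzero $e\in\g$ has an \emph{order} $d$, defined by
$|e^\sharp(x)|\asymp x^{d+k/2-1}$ as $x\to+\infty$. The growth condition in the
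definition of $\g_\beta$ says that $d\le0$. It bounds $\deg\ba$, since
$|\ba|\lesssim|\ba p|\,|p|$ for real $\ba$.

The next lemma takes the place of the invertibility of Widom's matrix.

\begin{lemma}\label{L:null}
The space $\mathcal N_\beta=\{f\in\f_\beta:f'\in\g_\beta\}$ has dimension at most
one. If $f\in\mathcal N_4$ and $f(+\infty)=0$, then $f=0$. If $f\in\mathcal N_1$,
then $f'$ cannot have negative order.
\end{lemma}

\begin{proof}
Let $f\in\mathcal N_\beta$ be nonconstant, and let $e=f'$ have order $d\le0$. The
function $f$ has finite limits at both ends of $J$. At an infinite end where
$\Theta$ is real, integration by parts shows that it differs from its limit by an
oscillating term of size $|x|^{d-k/2}$. At an infinite end where $\Theta$ is
imaginary, $\Psi$ decays exponentially by \eqref{L2}. On the half-line we extend
$f$ to $\R$ by the constant $f(0)$.

Define $\Phi$ on $\C_+$ by
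\[
 \Phi'=f\,e^\sharp\quad(\beta=4),\qquad \Phi'=e\,F\quad(\beta=1),
\]
where $F$ is as in the definition of $\f_1$, and $f$, $e$ are continued
analytically from $J$. On $J$ we have $\Im\Phi'=\pi ff'$.

On the half-line, $\Phi'$ is real for $z<0$, and \eqref{edge} makes it integrable
at $0$. For $\beta=1$, this is because $e=O(|z|^{\alpha/2})$ and
$F=O(|z|^{-\alpha/2})$. For $\beta=4$, we have $f=O(|z|^{\alpha/2})$, and the
equation $(\ba(0)X)'=\frac{\alpha}{2z}\ba(0)X+O(|z|^{-\alpha/2})$ gives
$e^\sharp=O(|z|^{-\alpha/2-1+\delta})$ for some $\delta>0$. In all cases we may
therefore normalize $\Phi$ so that $\Im\Phi=\frac\pi2f^2$ on $\R$.

On a ray inside any $\Sigma_j$,
\[
 |e|\lesssim|z|^{d+k/2-1}|e^{-i\Theta}|,\qquad
 |e^\sharp|\lesssim|z|^{d+k/2-1}|e^{i\Theta}| .
\]
Passing to the primitive $f$ or $F$ gains a factor $|z|^{1-k}$. This is automatic
where the integrand grows, and where it decays it follows from the definition of
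$\f_\beta$. Hence $\Phi'=O(|z|^{2d-1})$ on these rays.

By reflection, the function
\[
 \Phi(z)-\frac12\int_\R f(t)^2\Big(\frac1{t-z}-\frac t{1+t^2}\Big)dt
\]
is entire. It has finite order, because its imaginary part is
$O(\exp(C|z|^k))$, and it is $O(\log|z|)$ on all but finitely many rays. By the
Phragm\'en--Lindel\"of principle it is constant. Thus $\Im\Phi$ is the Poisson
integral of $\frac\pi2f^2$. By Hopf's lemma,
\begin{equation}\label{hopf}
 \Phi'(x)\ne0\ \text{ at every }x\in J\text{ where $f^2$ has a global maximum or
 minimum.}
\end{equation}

Let $\beta=4$. At a zero of $f$ we would have $\Phi'=0$, so $f$ has no zero in
$J$. If $f(+\infty)=0$, then $f$ oscillates about $0$, which is impossible. So
$f\mapsto f(+\infty)$ is injective on $\mathcal N_4$.

Let $\beta=1$. Then $f(+\infty)=0$ by \eqref{Xinf}. If also $f(-\infty)=0$, then
$f^2$ has a global maximum in $J$. There $e=0$, contrary to \eqref{hopf}. So
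$f\mapsto f(-\infty)$ is injective on $\mathcal N_1$. Since $f(-\infty)\neq0$,
the integral above grows like $\log|z|$ on rays. If $d<0$, however, $\Phi$ would
be bounded on them.
\end{proof}

\section{Proof of the main results}\label{S5}

\subsection{Theorems \ref{T1} and \ref{T2} for polynomial potentials}\label{S5.1}

\emph{Compactness.}
Put $x=R(1+\xi)$ and change gauge by $\operatorname{diag}(R^{-\rho},R^\rho)$. By
\eqref{Xinf}, $X$ has the form \eqref{WKB} with $L=R^k$ and with bounds
independent of $R$. So does $X_n$, once $n$ is large in terms of $R$.

Proposition \ref{P:osc} now gives $\delta,C>0$ such that, for all large $R$ and
uniformly for $x,y\in J_R=[R,(1+\delta)R]$,
\begin{equation}\label{scale}
 \limsup_n|T_n(x,y)|\le CR^{k/2-1},\qquad
 \limsup_n|\partial_yT_n(x,y)|\le CR^{k-2}.
\end{equation}
Indeed, otherwise we could choose $R\to\infty$ and $n=n(R)$ in contradiction to
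the proposition.

The functions $x^i\psi_l/\sigma$ are linearly independent. So \eqref{scale}, for
a single $R$, bounds the coefficients of $\partial_yT_n$ and of $T_n(\cdot,R)$.
Along a subsequence, $T_n$ therefore converges with all derivatives to
\[
 T(x,y)=\sum_je_j(x)f_j(y),\qquad f_j'\in\g .
\]
Here $(e_j)$ is a basis of a finite-dimensional space that contains $\g_\beta$
and whose elements satisfy \eqref{edge}. The limit satisfies \eqref{anti} and the
bounds \eqref{scale}.

\emph{The $f_j$ lie in $\f_\beta$.}
Let $\beta=4$. On the half-line $T_n(x,0)=0$, so $f_j(0)=0$. In an odd sector,
$K(x,z)\to0$ as $z\to\infty$, and $I(x,z)\to0$ by the limit of \eqref{I4}. Hence
$\sum_jf_j(z)\int_{x'}^xe_j\to0$ for all $x,x'$, and each $f_j(z)\to0$.

Let $\beta=1$. By \eqref{T*} we may assume that
$T_n^*(x,z)\to\sum e_j(x)F_j(z)$. Then $F_j'=(f_j')^\sharp$ and
$\Im F_j=\pi f_j$. On the half-line, $z^{\alpha/2}F_j$ is real for $z<0$, because
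$\sqrt{w}\,T_n^*$ is a Cauchy transform. In an even sector $K(z,y)$ grows
exponentially for suitable $y$, so the limit of \eqref{T*} gives $F_j(z)\to0$.

\emph{Terms of positive order vanish.}
Choose the $e_j$, of orders $d_j$, so that every nontrivial combination of those
of one order has that order. On $J_R$, the function $e_j$ is $R^{d_j+k/2-1}$ times
a wave. As $R\to\infty$ the amplitudes of these waves converge, up to a common
unimodular factor, to functions that are independent over $\R$. So \eqref{scale}
gives
\[
 |f_j|\lesssim R^{-d_j},\qquad|f_j'|\lesssim R^{-d_j+k/2-1}\qquad\text{on }J_R .
\]
Let $d_j>0$. Then $f_j(+\infty)=0$, and $f_j'$ is zero or has negative order.

We claim that $f_j'$ also satisfies \eqref{edge}. By \eqref{anti},
\[
 \sum_ie_i(x)f_i'(y)=-\Omega(x,y)-\sum_if_i'(x)e_i(y).
\]
Modulo functions of $y$ that satisfy \eqref{edge}, \eqref{Om} shows that the
right side is $[A_0\Psi(x),\Psi(y)]/xy$. This has order at most $0$ in $x$, since
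$\Psi(x)/x=O(x^{-3/4})$ and $k\ge\frac12$. So the coefficient of $e_j(x)$
vanishes in the quotient, as claimed.

Thus $f_j\in\mathcal N_\beta$, and Lemma \ref{L:null} gives $f_j=0$. Only a basis
of $\g_\beta$ remains, and \eqref{anti} becomes \eqref{sym}.

\emph{Uniqueness.}
Let $(g_j)$ be the difference of two solutions of \eqref{sym} in $\f_\beta$. Then
$\sum e_j(x)g_j'(y)$ is antisymmetric. Hence each $g_j'$ lies in $\g_\beta$, that
is, $g_j\in\mathcal N_\beta$. By Lemma \ref{L:null} this antisymmetric kernel has
rank at most one, so it vanishes and the $g_j$ are constant.

The space $\f_1$ contains no nonzero constant. If $\f_4$ contains one, then there
is neither a hard edge nor an odd sector. Every $e\in\g_4$ then has a primitive in
$\mathcal N_4$ vanishing at $+\infty$, so $r=0$ by Lemma \ref{L:null}.

The solution is therefore unique. It depends only on $K$, and so the whole
sequence converges. \qed

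\subsection{Smooth potentials}
Assume (S), with $c<1$. We return to the original variable. A quantity is called
\emph{moderate} if it is $O(n^C)$ for some $C$, and \emph{negligible} if it is
$O(n^{-C})$ for all $C$.

Let $f=p\sqrt w$ with $\deg p\le n+1$. The Bernstein--Walsh inequality gives a
large constant $B$ such that
\begin{equation}\label{range}
 |f(x)|\le|x|^{-n}\|f\|_\infty\qquad(|x|\ge B/16).
\end{equation}
On bounded sets, $e^{-V/2}$ varies by a bounded factor over intervals of length
$1/n$. Markov's inequality on such intervals shows that $\|f\|_1$, $\|f\|_2$ and
$\|f\|_\infty$ agree up to moderate factors. Up to such factors they also control
$\|xf\|_2$, $\|p'\sqrt w\|_2$, $\|f'\|_1$ and $\|x^{-\alpha/2}f\|_\infty$.

It follows that $M_4^{-1}$ and $M_1^{-1}$ are moderate. For $\beta=4$, integrate
\eqref{E1} in $y$ and use $\int S(y,y)\,dy=n$. For $\beta=1$, Lemma \ref{L:1}
gives
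\[
 \|D(x,\cdot)\|_2^2=\int S(x,y)\,\partial_yD(x,y)\,dy
 \le n^CS(x,x)\|D(x,\cdot)\|_2,
\]
so that $\int\|D(x,\cdot)\|_2\,dx\le n^{C+1}$.

Let $m=\lfloor n^{c/4}\rfloor$. By Jackson's theorem there is a polynomial $P$ of
degree $m$ with $P-U$ negligible in $C^2(\overline J\cap[-B,B])$. Put
$U^\circ=P+(8x/B)^{2m}$. On $J$, the difference $U^\circ-U$ is negligible for
$|x|\le B/16$, and $U^\circ\ge U-1$ for $|x|\le B$. For $|x|\ge B$ we have
$|P(x)|\le C(4|x|/B)^m$, so $U^\circ\ge\frac12(8x/B)^{2m}$. Thus \eqref{range}
also holds for $U^\circ$.

The three Gram matrices of the polynomials $p_j$ therefore change negligibly when
$U$ is replaced by $U^\circ$; for $\beta=4$ write the entries as
$\frac12\int(p_jp_l'-p_j'p_l)w$. Their inverses are moderate. So the rescaled
kernels and their first derivatives change negligibly, and we may assume
$U=U^\circ$. Section \ref{S2} then applies, with coefficients of degree at most
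$2m$.

By \eqref{ladder}, \eqref{Om}, \eqref{Wid}, \eqref{Kg} and \eqref{range}, the
polynomial $\sigma A$ and the coefficients of $T(\cdot,y)$ and $\partial_yT$ are
moderate on $\overline J\cap[-B/16,B/16]$, uniformly in $y$. The rescaling and the
change of gauge in Proposition \ref{P:lim} cost moderate factors. By Markov's
inequality, the $j$th Taylor coefficient of each of these polynomials in the
rescaled variable is $O\big(n^C(Cm^2h)^j\big)$, and $m^2h\le n^{-c/2}$. Each is
therefore a polynomial of bounded degree plus a remainder that tends to zero
locally uniformly in $\C$. The same holds for $T^*(\cdot,z)$, by the integral
formula for $K(z,y)T^*(x,z)$ in the proof of Lemma \ref{L:1}.

Bounded degree was used in Proposition \ref{P:lim}, in the extraction of a
subsequence in \S\ref{S5.1}, and in Proposition \ref{P:osc}. In the first two
places the remainders disappear in the limit. The third is applied with $n$ as
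large as we like in terms of $R$, so we may assume that the remainders are
$O(e^{-L})$. We define $M$ and $N$ from the parts of bounded degree. The
remainders then change the amplitudes in \eqref{St} and the value
$S^*(\bar z,z)$ by exponentially small amounts, and the proof is unaffected. \qed

\subsection{The corollaries}

\begin{proof}[Proof of Corollary \ref{C1}]
The correlation functions are Pfaffians in the entries of \eqref{matrix}, so they
converge locally uniformly. Hadamard's inequality dominates the
inclusion--exclusion series for gap probabilities. At a hard edge, convergence of
$z^{-\alpha_n/2}\Psi_n$ and of the coefficients gives
$\widehat S(\xi,\xi)=O(\xi^{\delta-1})$ near $0$, uniformly, for some $\delta>0$.
So the expected number of eigenvalues in $(0,\eta)$ is uniformly small as
$\eta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
The three regimes satisfy (S). The cited papers prove locally uniform convergence
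of $\widehat K$. The limits have infinite rank because $\psi_1/\psi_2$ has
infinitely many zeros. So Theorem \ref{T1} applies.

For \eqref{PII} we have $k=3$ and $\g_\beta=\operatorname{span}(\psi_1,\psi_2)$.
By \eqref{Om},
\[
 \Omega=4(x+y)(\psi_1\otimes\psi_1+\psi_2\otimes\psi_2)
 +4q(\psi_1\otimes\psi_2+\psi_2\otimes\psi_1).
\]
So \eqref{sym} gives, for some constant $\kappa$,
\[
 f_1'=-4y\psi_1-(2q+\kappa)\psi_2,\qquad f_2'=-4y\psi_2-(2q-\kappa)\psi_1 .
\]
Elements of $\f_\beta$ vanish at both ends of $\Gamma_\beta$. This fixes the
constants of integration, and $\int_{\Gamma_\beta}f_2'=0$ gives $\kappa$ if the
denominator is nonzero.

If $\int_{i\R}\psi_1=0$, then both $\psi_1$ and the odd function $\psi_2$ have
primitives in $\mathcal N_4$, contrary to Lemma \ref{L:null}. Suppose
$\int_\R\psi_1=0$. The uniqueness of $X$ gives
$\chi_1(-x)=-\overline{\chi_1(x)}$, so $\int_\R\chi_1=0$. Then $\psi_1$, which
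has order $-\frac12$, has a primitive in $\mathcal N_1$. This also contradicts
the lemma.
\end{proof}

\subsection{The rate in the bulk}

\begin{proof}[Proof of Theorem \ref{T3}]
It suffices to argue along subsequences on which $x_0$ converges. The moments of
$\phi_n^2$ and $\phi_{n-1}^2$ are bounded by \eqref{range}, and on the half-line
$\alpha\int\phi_j^2/t=\int V'\phi_j^2=O(n)$. By \eqref{ladder}, $\sigma A/n$ is
bounded, so we may assume $A/n\to\widehat A$.

Freeze the coefficients of $\Psi'=A\Psi$ on intervals of length $C/n$ and let
$C\to\infty$. This shows that the zeros of $p_n$ have limiting density
$\pi^{-1}(\det\widehat A)_+^{1/2}$. That density is also $\omega$ \cite{ST}. So
$\det\widehat A>0$ near $x_0$.

Let $\varphi'=\sqrt{\det A}/n$ and $\varphi(x_0)=0$. The WKB theorem for distinct
eigenvalues \cite[Ch.~VII]{Wa} gives conjugate solutions
$Y^\pm=p^\pm e^{\pm in\varphi}$ on a fixed disc about $x_0$. The $p^\pm$ are
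bounded, and $[p^+,p^-]$ is bounded away from zero. Write $X=c_+Y^++c_-Y^-$. Then
$2\pi i\Psi=c_0Y^+-\bar c_0Y^-$, where $c_0=c_+-\bar c_-\neq0$.

On an arc where $\Im\varphi=\eta>0$ is fixed and small, $\psi_1\chi_1$ contains a
term of modulus $\asymp|c_0c_-|e^{2n\eta}$ whose argument turns rapidly. Its other
terms are $O(|c_0|(|c_+|+|c_-|))$. As $\Im(\psi_1\chi_1)\ge0$, we must have
$|c_-|\lesssim e^{-2n\eta}|c_+|$. From $[X,\bar X]=-2\pi i$ we then get
$|c_+|\asymp1$.

Hence \eqref{WKB} holds with $L=n$ on a smaller disc about $x_0$. The part of
\eqref{St} that comes from $K$ gives $K(x_0,x_0)=n\varphi'(x_0)/\pi+O(1)$ and
$\widehat K=K^\infty+O(1/n)$, with derivatives. Proposition \ref{P:osc} gives the
stated bounds for $\widehat T$ and $\partial_\eta\widehat T$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFG} F. Bekerman, A. Figalli, A. Guionnet, Transport maps for
$\beta$-matrix models and universality, Comm. Math. Phys. 338 (2015).

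\bibitem{BI} P. Bleher, A. Its, Double scaling limit in the random matrix model:
the Riemann--Hilbert approach, Comm. Pure Appl. Math. 56 (2003).

\bibitem{BS} A. Borodin, E. Strahov, Averages of characteristic polynomials in
random matrix theory, Comm. Pure Appl. Math. 59 (2006).

\bibitem{BEY} P. Bourgade, L. Erd\H os, H.-T. Yau, Universality of general
$\beta$-ensembles, Duke Math. J. 163 (2014); Edge universality of beta ensembles,
Comm. Math. Phys. 332 (2014).

\bibitem{BH} P. Bourgade, J. Huang, Loop equations characterize random matrix
statistics, arXiv:2607.07617.

\bibitem{BN} E. Br\'ezin, H. Neuberger, Multicritical points of unoriented random
surfaces, Nuclear Phys. B 350 (1991).

\bibitem{dB} N. G. de Bruijn, On some multiple integrals involving determinants,
J. Indian Math. Soc. 19 (1955).

\bibitem{CI} Y. Chen, M. E. H. Ismail, Ladder operators and differential
equations for orthogonal polynomials, J. Phys. A 30 (1997).

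\bibitem{CK1} T. Claeys, A. B. J. Kuijlaars, Universality of the double scaling
limit in random matrix models, Comm. Pure Appl. Math. 59 (2006).

\bibitem{CK2} T. Claeys, A. B. J. Kuijlaars, Universality in unitary random
matrix ensembles when the soft edge meets the hard edge, Contemp. Math. 458
(2008).

\bibitem{CV} T. Claeys, M. Vanlessen, Universality of a double scaling limit near
singular edge points in random matrix models, Comm. Math. Phys. 273 (2007).

\bibitem{DG} P. Deift, D. Gioev, Universality in random matrix theory for
orthogonal and symplectic ensembles, Int. Math. Res. Pap. (2007); Universality at
the edge of the spectrum for unitary, orthogonal and symplectic ensembles of
random matrices, Comm. Pure Appl. Math. 60 (2007).

\bibitem{DGKV} P. Deift, D. Gioev, T. Kriecherbauer, M. Vanlessen, Universality
for orthogonal and symplectic Laguerre-type ensembles, J. Stat. Phys. 129 (2007).

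\bibitem{FFG} P. J. Forrester, N. E. Frankel, T. M. Garoni, Asymptotic form of
the density profile for Gaussian and Laguerre random matrix ensembles with
orthogonal and symplectic symmetry, J. Math. Phys. 47 (2006).

\bibitem{KS} T. Kriecherbauer, M. Shcherbina, Fluctuations of eigenvalues of
matrix models and their applications, arXiv:1003.6121.

\bibitem{KRV} M. Krishnapur, B. Rider, B. Vir\'ag, Universality of the stochastic
Airy operator, Comm. Pure Appl. Math. 69 (2016).

\bibitem{RW} B. Rider, P. Waters, Universality of the stochastic Bessel operator,
Probab. Theory Related Fields 175 (2019); arXiv:1610.01637.

\bibitem{ST} E. B. Saff, V. Totik, Logarithmic Potentials with External Fields,
Springer, 1997.

\bibitem{SV} M. K. \c Sener, J. J. M. Verbaarschot, Universality in chiral random
matrix theory at $\beta=1$ and $\beta=4$, Phys. Rev. Lett. 81 (1998).

\bibitem{Sh} M. Shcherbina, Orthogonal and symplectic matrix models: universality
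and other properties, Comm. Math. Phys. 307 (2011); arXiv:1004.2765.

\bibitem{TW} C. A. Tracy, H. Widom, Correlation functions, cluster functions, and
spacing distributions for random matrices, J. Stat. Phys. 92 (1998).

\bibitem{Wa} W. Wasow, Asymptotic Expansions for Ordinary Differential Equations,
Interscience, 1965.

\bibitem{W} H. Widom, On the relation between orthogonal, symplectic and unitary
matrix ensembles, J. Stat. Phys. 94 (1999).

\end{thebibliography}
\end{document}
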